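# Iitaka's subadditivity conjecture for $p$-adic analytic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a finite extension of $\mathbb Q_p$, and let $f\colon X\to Y$ be a fibration from a smooth, proper rigid analytic space to a smooth projective variety over $K$, with very general fiber $F$. We study Iitaka's inequality $\kappa(X)\geq\kappa(F)+\kappa(Y)$ without assuming that $X$ is algebraic. We prove that it holds for every fibration over an abelian variety $A$ if and only if $A$ has potentially good reduction, and that it is an equality when $Y$ is of general type. In particular, Tate curves are the only curves over which it fails. As preparation, we prove a $p$-adic analytic form of the Green–Lazarsfeld–Simpson theorem on cohomology jump loci.

## 1. Introduction

The classification of varieties proceeds by decomposing them into fibrations, so it is important to know how the Kodaira dimension behaves in a fibration. Iitaka's conjecture predicts that if $f\colon X\to Y$ has very general fiber $F$, then
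$$\kappa(X)\geq \kappa(F)+\kappa(Y).\tag{1.1}$$

For complex projective varieties, (1.1) was proved by Kawamata over curves [Kaw82], by Viehweg over bases of general type [Vie83], and by Cao–Păun over abelian varieties [CP17] (see also [HPS18], and [Wan21] for Kähler manifolds). By [Kaw85], the whole projective case follows from the recent proofs of the existence of good minimal models [OAI26, HJL26]. For arbitrary compact complex manifolds the inequality is false (see [Uen75, §15]). It fails even over curves of genus at least two, as one sees by pulling back the twistor family of a two-dimensional torus along a map of large degree.

Ueno [Uen87] began the classification of proper rigid analytic spaces by Kodaira dimension. Such a space need not be algebraic, and neither Kähler metrics nor a minimal model program are available on it. To our knowledge, the status of (1.1) for these spaces was unknown beyond surfaces, even over curves.

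### Main contributions

In this work, we settle the question over abelian varieties, over varieties of general type, and over curves. Let $K$ be a finite extension of $\mathbb Q_p$.

**Definition 1.1.** A *manifold* is a smooth, proper, geometrically connected rigid analytic space over a finite extension of $K$. A *fibration* is a surjective morphism with geometrically connected fibers from a manifold to a smooth projective variety.

We make no assumption on the reduction of a manifold. Our first result shows that the answer nevertheless depends on the reduction of the base.

**Theorem A.** *Let $A/K$ be an abelian variety. The following are equivalent:*

1. *every fibration $X\to A$ satisfies $\kappa(X)\geq\kappa(F)$;*
2. *$A$ has potentially good reduction.*

*If (2) fails, there is a smooth fibration $X\to A$ of relative dimension two with $\kappa(F)=0$ and $\kappa(X)=-\infty$.*

Our second result shows that the twistor examples have no $p$-adic counterpart.

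**Theorem B.** *If $f\colon X\to Y$ is a fibration and $Y$ is of general type, then $\kappa(X)=\kappa(F)+\dim Y$.*

**Corollary C.** *Let $Y/K$ be a smooth projective variety.*

1. *If $Y$ is a curve, then (1.1) fails for some fibration over $Y$ if and only if $Y$ has genus one and $|j(Y)|>1$.*
2. *If $Y$ has maximal Albanese dimension and its Albanese variety has potentially good reduction, then (1.1) holds for every fibration over $Y$.*

Good reduction enters through the next theorem. A *torsion coset* is the translate of an abelian subvariety by a torsion point.

**Theorem D.** *Let $f\colon X\to A$ be a morphism from a manifold to an abelian variety with potentially good reduction. For all $i,j,k\geq0$ and $m\geq1$, the sets*
$$\{P: h^j(X,\Omega^i_X\otimes f^*P)\geq k\}\qquad\text{and}\qquad\{P: h^0(X,\omega_X^m\otimes f^*P)\neq0\}$$
*are finite unions of torsion cosets in $A^\vee(\overline K)$.*

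For complex projective $X$, this is due to Green–Lazarsfeld and Simpson [GL91, Sim93], and to Chen–Hacon and Lai for pluricanonical bundles [CH04, Lai11]. In our setting, it is false without the hypothesis on $A$ (Remark 7.3). We do not decide (1.1) for other bases, or for spaces defined only over $\mathbb C_p$.

### Preparatory results

We first transfer Kollár's vanishing theorem [Kol86] and the effective bounds of Popa–Schnell [PS14] to rigid spaces. Theorem B then follows by Viehweg's method.

Theorem A follows the plan of [HPS18], which has two transcendental steps that we must replace. The first is Simpson's theorem. We attach a $p$-adic character $\chi$ to a line bundle, as in [Tat67, DW05], and show that every element of the Iwasawa algebra vanishing at $\chi$ vanishes at all powers of $\chi$ (Lemma 5.2). Esnault–Kerz [EK21] used Frobenius weights to a similar end for $\ell$-adic characters. The second step uses singular Hermitian metrics to bound the rank of a unipotent direct image. We replace it by a short argument with the injectivity theorem (Proposition 6.2).

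### Organization

Section 2 contains background, and Section 3 treats direct images of pluricanonical bundles. We prove Theorem B in Section 4 and Theorem D in Section 5. Sections 6 and 7 contain the two implications of Theorem A, and Section 8 deduces Corollary C.

### Conventions

We replace $K$ by a finite extension whenever convenient. We write $C$ for its completed algebraic closure and $G_K$ for its absolute Galois group. We identify a projective variety with its analytification, and omit pullbacks of line bundles from the notation when no confusion can arise. For $f\colon X\to Y$, we put $\mathscr F_m=f_*\omega_X^m$.

A Zariski open subset is *big* if its complement has codimension at least two. A point is *very general* if it avoids a suitable countable union of proper Zariski closed subsets. By Baire's theorem, a variety with a smooth $K$-point has very general $K$-points.

## 2. Preliminaries on rigid analytic spaces

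In this section, we list the foundational results that we need and describe the Kodaira dimension of a morphism.

### 2.1. Foundations

We use the following freely:

- coherence of proper direct images, base change, semicontinuity, Stein factorization and GAGA [Kie67, Köp74, Con06];
- irreducible components and normalization [Con99];
- Serre duality [vdP92] and generic smoothness [BH22];
- functorial resolution and principalization [Tem18].

Generic smoothness, applied to the universal divisor, gives Bertini's theorem for base point free linear systems.

We also need two extension theorems. A section of a vector bundle on a big open subset of a smooth space extends to the whole space [Lüt74]. A meromorphic map from a normal space to a proper reduced space is defined on a big open subset; this is [MR21, Theorem 3.1], whose proof is due to Conrad. Together they give $\mu_*\omega_{X'}^m=\omega_X^m$ for any modification $\mu\colon X'\to X$ of manifolds.

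**Lemma 2.1.** *Let $\pi\colon Z\to X$ be a proper, surjective, generically étale morphism of smooth rigid spaces. A meromorphic top form $u$ on $X$ is holomorphic if $\pi^*u$ is.*

*Proof.* If a prime divisor $E'$ lies over $E$ with ramification index $e$, then $\operatorname{ord}_{E'}\pi^*u=e\operatorname{ord}_Eu+e-1$. This is negative when $\operatorname{ord}_Eu<0$. ∎

### 2.2. Kodaira dimension

Let $f$ be a morphism from a manifold $X$ onto a projective variety $Y$ with generic point $\eta$. The ring $R_f=\bigoplus_{m\geq0}(\mathscr F_m)_\eta$ is a graded domain of meromorphic pluricanonical forms on $X$. Put
$$\kappa(f)=\operatorname{trdeg}_{K(Y)}R_f-1,$$
with $\kappa(f)=-\infty$ if $R_f$ vanishes in positive degrees. When $Y$ is a point, we obtain the canonical ring $R(X)$ and the Kodaira dimension $\kappa(X)$.

Suppose that $f$ has geometrically connected fibers. At a very general point, every $\mathscr F_m$ commutes with base change and every multiplication map $\operatorname{Sym}^k\mathscr F_m\to\mathscr F_{km}$ has its generic rank. Hence $\kappa(f)=\kappa(F)$.

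**Lemma 2.2.** *If $L$ is ample on $Y$ and $\omega_X^m\otimes L^{-1}$ has a nonzero section $u$ for some $m\geq 1$, then $\kappa(X)=\kappa(f)+\dim Y$.*

*Proof.* A homogeneous element of $R_f$ has the form $a/b$, with $a\in H^0(\mathscr F_k\otimes L^n)$ and $b\in H^0(L^n)$. It equals $au^n/bu^n$, a ratio of elements of $R(X)$. Thus $R(X)\subset R_f$ have the same fraction field. ∎

## 3. Direct images of pluricanonical bundles

In this section, we prove an injectivity theorem and deduce uniform bounds for the sheaves $\mathscr F_m$.

### 3.1. Injectivity and vanishing

Let $Z/K$ be smooth and proper, and let $D$ be a reduced simple normal crossing divisor on $Z$. Lan–Liu–Zhu [LLZ23], extending [Sch13a], proved that the Hodge–de Rham spectral sequence of $\Omega_Z^\bullet(\log D)(-D)$ degenerates at $E_1$. We apply this as in the algebraic case [EV92, Amb14].

**Proposition 3.1.** *If $D'\geq0$ is supported on $D$, then $H^j(Z,\omega_Z(D))\to H^j(Z,\omega_Z(D+D'))$ is injective for all $j$.*

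*Proof.* The inclusion
$$\Omega_Z^\bullet(\log D)(-D-D')\subset\Omega_Z^\bullet(\log D)(-D)$$
is a quasi-isomorphism. Indeed, its cokernel is filtered by complexes $\Omega_Z^\bullet(\log D)(-G)\otimes\mathscr O_{D_i}$, where $G\geq D$ is supported on $D$ and $D_i$ is a component of $D$. If $D_i=\{x=0\}$ locally, contraction with $x\partial_x$ is a homotopy from zero to multiplication by $\operatorname{mult}_{D_i}G\neq0$.

By degeneration, $\mathbb H^j(\Omega_Z^\bullet(\log D)(-D))\to H^j(\mathscr O_Z(-D))$ is surjective. Hence so is $H^j(\mathscr O_Z(-D-D'))\to H^j(\mathscr O_Z(-D))$. Now apply Serre duality. ∎

**Proposition 3.2.** *Let $X$ be smooth and proper, and let $f\colon X\to\mathbb P^N$ be a morphism. Then $H^j(\mathbb P^N,f_*\omega_X(l))=0$ for $j,l\geq1$.*

*Proof.* Let $L=f^*\mathscr O(l)$, and let $q$ be a general form of degree $2l$. The double cover $\pi\colon Z=\{y^2=f^*q\}\to X$ and its divisor $D=\{y=0\}$ are smooth, and
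$$\pi_*\omega_Z(D)=(\omega_X\otimes L)\oplus(\omega_X\otimes L^2).$$
By Proposition 3.1, multiplication by $q^k$ is injective on $H^1(X,\omega_X\otimes L)$. For large $k$, it kills the subspace $H^1(\mathbb P^N,f_*\omega_X(l))$ by Serre vanishing. This proves the case $j=1$.

For $j\geq2$, we use induction on $N$. A general hyperplane has smooth preimage $X_H$ and contains no associated point of $R^1f_*\omega_X$. Thus
$$0\to f_*\omega_X\to f_*\omega_X(1)\to f_*\omega_{X_H}\to0$$
is exact. By induction, $H^j(f_*\omega_X(l))$ injects into $H^j(f_*\omega_X(l+1))$ for all $l\geq1$. We conclude by Serre vanishing. ∎

### 3.2. Cyclic covers

Let $M$ be a line bundle on a manifold $X$, and let $0\neq s\in H^0(X,M^m)$. Let $\pi\colon Z\to X$ be a $\mu_m$-equivariant resolution of the cyclic cover $\{t^m=s\}$, so that $t\in H^0(Z,M)$. We choose it so that $\pi$ is étale outside $\operatorname{div}s$ and $D=(\pi^*\operatorname{div}s)_{\rm red}$ has simple normal crossings. The space $Z$ may be disconnected.

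Let $\mathscr G_s$ be the direct summand of $\pi_*\omega_Z$ on which $\mu_m$ acts by the same character as on $t$. Multiplication by $t^{m-1}$ makes its sections invariant. By Lemma 2.1, this gives an embedding
$$\mathscr G_s\subset\omega_X\otimes M^{m-1}.\tag{3.1}$$

The next two results adapt arguments of [Vie83, PS14]. In both, $f\colon X\to Y$ is any morphism from a manifold to a projective variety.

**Lemma 3.3.** *Let $N$ be a line bundle on $Y$ such that $\mathscr F_m\otimes N^m$ is nonzero and globally generated. Then $\mathscr F_m\otimes N^{m-1}$ is a direct summand of $g_*\omega_Z$ for some smooth proper $Z$ and some $g\colon Z\to Y$.*

*Proof.* After modifying $X$, the image of $f^*\mathscr F_m\to\omega_X^m$ is $\omega_X^m(-E)$ for a divisor $E\geq0$. Put $M=\omega_X\otimes N$. Then $M^m(-E)$ is globally generated, so $M^m$ has a section $s=s_Es_B$ with divisor $E+B$, where $B$ is smooth. We claim that
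$$\omega_X\otimes M^{m-1}(-E)\subset\mathscr G_s\subset\omega_X\otimes M^{m-1}.$$
Both outer sheaves have direct image $\mathscr F_m\otimes N^{m-1}$, so the claim proves the lemma.

Work locally and trivialize the line bundles. We must show that $s_Eu/t^{m-1}$ is holomorphic on $Z$ for every holomorphic top form $u$ on $X$. The space $X_1=\{y^m=s_B\}$ is smooth, and $u/y^{m-1}$ is holomorphic on it. On a smooth, proper, generically étale cover of both $Z$ and $X_1$, the function $w=t/y$ satisfies $w^m=s_E$, so it is holomorphic. Therefore
$$s_Eu/t^{m-1}=w\cdot u/y^{m-1}$$
is holomorphic there, and Lemma 2.1 applies. ∎

**Proposition 3.4.** *Let $L$ be very ample on $Y$, and put $d=\dim Y$. For $l\geq m(m+d)$, the sheaf $\mathscr F_m\otimes L^l$ is globally generated and has no higher cohomology.*

*Proof.* Assume $\mathscr F_m\neq0$, and let $k\geq0$ be minimal such that $\mathscr F_m\otimes L^{mk}$ is globally generated. By Lemma 3.3 and Proposition 3.2, $\mathscr F_m\otimes L^l$ has no higher cohomology for $l>(m-1)k$. By Castelnuovo–Mumford regularity, it is globally generated for $l\geq(m-1)k+d+1$. If $k>m+d$, this range includes $l=m(k-1)$, contradicting minimality. Hence $k\leq m+d$, and both assertions follow. ∎

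## 4. Fibrations over varieties of general type

In this section, we prove Theorem B by Viehweg's fiber product method. We first show that it is enough to construct forms over a big open subset of the base.

**Lemma 4.1.** *After modifying the source and target of a fibration $f\colon X\to Y$, we may assume that for every big open $Y_0\subset Y$, every pluricanonical form on $f^{-1}(Y_0)$ extends to $X$.*

*Proof.* Only finitely many prime divisors $E\subset X$ satisfy $\operatorname{codim}f(E)\geq2$, since they lie in the non-smooth locus of $f$. For such an $E$, let $a(E,Y)\geq0$ be the vanishing order along $E$ of $f^*\omega_Y\to\Omega_X^{\dim Y}$.

Let $Y_1\to Y$ be a smooth projective modification which principalizes the ideal of $f(E)$. By [MR21, Theorem 3.1], the map $X\dashrightarrow Y_1$ is defined at the general point of $E$. It maps $E$ into the support of $K_{Y_1/Y}$, so $a(E,Y_1)<a(E,Y)$. Repeating this finitely many times, we reach a model $Y'$ on which each such $E$ dominates a divisor.

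Resolve $X\dashrightarrow Y'$ by $\mu\colon X'\to X$ and $f'\colon X'\to Y'$. Every prime divisor which $f'$ maps into codimension at least two is contracted by $\mu$. Hence a pluricanonical form on the preimage of a big open subset of $Y'$ defines a form on a big open subset of $X$. This form extends to $X$ and pulls back to $X'$. ∎

*Proof of Theorem B.* We may assume that $\mathscr F_m\neq0$ for some $m\geq 1$, as otherwise both sides are $-\infty$. Choose a model as in Lemma 4.1. Let $L$ be very ample on $Y$, and put $c=m(m+\dim Y)$. Let $Y_0$ be a big open subset over which $\mathscr F_m$ is locally free and $f$ is equidimensional, hence flat.

Let $V$ be the $r$-fold fiber product of $f^{-1}(Y_0)$ over $Y_0$. It is a local complete intersection, flat over $Y_0$, with smooth connected general fiber. Thus it is reduced and irreducible, with invertible dualizing sheaf
$$\omega_V=\Big(\bigotimes_i\operatorname{pr}_i^*\omega_X\Big)\otimes\omega_Y^{1-r}.$$
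By flat base change and the projection formula, the direct image of $\omega_V^m$ is $\mathscr F_m^{\otimes r}\otimes\omega_Y^{m(1-r)}$.

Let $\nu\colon V^\nu\to V$ be the normalization, with conductor $\mathfrak c$. Duality for finite maps of affinoid algebras gives $\omega_{V^\nu}=\mathfrak c\,\nu^*\omega_V$. Since $\mathfrak c$ is a divisorial ideal of $\mathscr O_{V^\nu}$, every $m$-canonical form on a resolution of $V$ lies in $\mathfrak c\,\nu^*\omega_V^m$. Since $\mathfrak c\subset\mathscr O_V$, it is a section of $\omega_V^m$.

Let $f_r\colon X_r\to Y$ be a resolution of the main component of the full fiber product. Over $Y_0$, we have obtained an injection
$$f_{r*}\omega_{X_r}^m\longrightarrow\mathscr F_m^{\otimes r}\otimes\omega_Y^{m(1-r)}$$
which is generically an isomorphism. Apply Proposition 3.4 to $f_r$, and compose with the nonzero multiplication map $\mathscr F_m^{\otimes r}\to\mathscr F_{mr}$. This gives a nonzero section of $\mathscr F_{mr}\otimes\omega_Y^{m(1-r)}\otimes L^c$ over $Y_0$.

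The constant $c$ does not depend on $r$. As $\omega_Y$ is big, we can choose $r$ so that $\omega_Y^{m(r-1)}\otimes L^{-c-1}$ has a nonzero section. We obtain a nonzero section $u$ of $\omega_X^{mr}\otimes L^{-1}$ on $f^{-1}(Y_0)$. By Lemma 4.1, $ub$ extends to $X$ for every $b\in H^0(Y,L)$. Since $L$ is globally generated, $u$ itself extends. Lemma 2.2 completes the proof. ∎

## 5. Cohomology jump loci

In this section, we prove Theorem D. We assume that $A/K$ has good reduction, and put
$$T=T_pA,\qquad V=T\otimes\mathbb Q_p,\qquad\Lambda=\mathbb Z_p[[T]].$$

### 5.1. Galois-equivariant characters

**Lemma 5.1.** *Some $\sigma\in G_K$ acts semisimply on $V$, with eigenvalues $\alpha_i$ satisfying*
$$\textstyle\prod_i\alpha_i^{n_i}=1\ \text{ with } n_i\in\mathbb Z\quad\Longrightarrow\quad\sum_i n_i=0.\tag{5.1}$$

*Proof.* Let $G\supset I$ be the images in $\mathrm{GL}(V)$ of $G_K$ and its inertia subgroup, and let $\mathbf G\supset\mathbf I$ be their Zariski closures. Enlarging $K$, we assume that $\mathbf G$ is connected. The representation $V$ is crystalline [Fon82]. The linearized Frobenius on $D_{\rm cris}(V^\vee)$ is induced by the Frobenius endomorphism of the reduction of $A$, so it is semisimple and pure of weight one.

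We first show that $\mathbf G$ contains the scalars. By Chevalley's theorem, $\mathbf G$ is the stabilizer of a subspace $W$ in a finite sum of spaces $V^{\otimes a}\otimes(V^\vee)^{\otimes b}$. Grade this sum by $b-a$. Frobenius has different weights in different degrees, so $D_{\rm cris}(W)$ is graded. As $D_{\rm cris}$ is exact and preserves dimensions on crystalline representations, $W$ is graded. Thus the scalars stabilize $W$.

For each tuple $(n_i)$ with nonzero sum, consider the elements of $\mathbf G$ whose eigenvalues, in some order, satisfy the corresponding relation. They form a Zariski closed subset, which is proper because it misses a general scalar. Every nonempty open subset of $G$ is Zariski dense in $\mathbf G$. By Baire's theorem, some $\gamma\in G$ satisfies (5.1).

Let $\gamma=\gamma_s\gamma_u$ be its Jordan decomposition. A faithful representation of $\mathbf G/\mathbf I$ is an unramified subquotient of a sum of tensor spaces. Its crystalline Frobenius is semisimple, and hence so is its Galois Frobenius. Therefore $\mathbf G/\mathbf I$ is of multiplicative type, and $\gamma_u\in\mathbf I(\mathbb Q_p)$.

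Since $V$ is Hodge–Tate, Sen's theorem [Sen73] says that $I$ is open in $\mathbf I(\mathbb Q_p)$. Thus $\gamma_u^{p^k}\in I$ for large $k$. Then $\gamma_s^{p^k}$ lies in $G$ and has the required properties. ∎

A continuous character $\chi\colon T\to1+p\mathscr O_C$ extends to a homomorphism $\Lambda\to\mathscr O_C$, which we write as $\theta\mapsto\theta(\chi)$. We call $\chi$ *equivariant* if $\chi(\tau t)=\tau(\chi(t))$ for all $\tau\in G_K$ and $t\in T$.

**Lemma 5.2.** *There is an integer $e\geq2$ with the following property. If $\chi\equiv1\bmod p^e$ is equivariant and $\theta\in\Lambda$ satisfies $\theta(\chi)=0$, then $\theta(\chi^a)=0$ for all $a\in\mathbb Z$.*

*Proof.* Take $\sigma$ as in Lemma 5.1, and let $E/\mathbb Q_p$ be a finite extension containing its eigenvalues. Choose linear coordinates on $\operatorname{Hom}(T,C)$ in which $y\mapsto y\circ\sigma$ is $(y_i)\mapsto(\alpha_iy_i)$. Choose a closed polydisc $\mathbb D$ in these coordinates and an integer $e$ such that
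$$\operatorname{Hom}(T,p^e\mathscr O_C)\subset\mathbb D\subset\operatorname{Hom}(T,p^2\mathscr O_C).$$
On $\mathbb D$, we have a convergent expansion $\theta(\exp y)=\sum_n c_ny^n$.

Put $x=\log\chi\in\mathbb D$. By equivariance, $\theta(\chi\circ\sigma^k)=\sigma^k(\theta(\chi))=0$ for all $k\geq0$. Thus
$$\sum_\lambda b_\lambda\lambda^k=0,\qquad\text{where } b_\lambda=\sum_{\alpha^n=\lambda}c_nx^n.$$
By (5.1), all monomials in a given $b_\lambda$ have the same total degree. In particular, each $b_\lambda$ is a finite sum, and $b_\lambda\to0$.

Polynomials are uniformly dense in the continuous functions $\mathscr O_E\to E$ by the non-Archimedean Weierstrass theorem. Hence $\sum_\lambda b_\lambda\varphi(\lambda)=0$ for every such function $\varphi$. Taking characteristic functions of discs which shrink to $\lambda$, we get $b_\lambda=0$. So every homogeneous part of $\sum c_ny^n$ vanishes at $x$, and the series vanishes at $ax$. ∎

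### 5.2. From line bundles to characters

Let $\mathcal A/\mathscr O_K$ be the abelian scheme extending $A$. Let $U\subset A^\vee(K)=\mathcal A^\vee(\mathscr O_K)$ be the kernel of reduction modulo $p^e$. It is an open pro-$p$ subgroup.

We recall the construction of [Tat67, DW05]. Regard $Q\in U$ as a rigidified line bundle on $\mathcal A$. Given $k$, the bundle $[p^n]^*Q\cong Q^{p^n}$ is trivial modulo $p^k$ for large $n$. It has a unique trivialization compatible with the rigidification, and translation by $A[p^n](C)$ scales this trivialization by a character with values in $(\mathscr O_C/p^k)^\times$.

In the limit, we obtain a generator of $Q\otimes\widehat{\mathscr O}$ on the pro-étale $T$-torsor $\varprojlim_{[p]}A_C$. Thus $Q\otimes\widehat{\mathscr O}$ is the twist $\widehat{\mathscr O}(\chi_Q)$ by a continuous character $\chi_Q$ of $T$. By uniqueness of the trivializations, $\chi_Q$ is equivariant, $\chi_Q\equiv1\bmod p^e$, and $\chi_{Q^a}=\chi_Q^a$.

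For a smooth proper $Z/K$ with a morphism to $A$, put
$$b_Z(Q)=\sum_{i,j}h^j(Z,\Omega_Z^i\otimes Q).$$

**Proposition 5.3.** *If $Q\in U$, then $b_Z(Q^a)\geq b_Z(Q)$ for all $a\in\mathbb Z$.*

*Proof.* By [Sch13b, Proposition 3.23] and the projection formula, there is a $G_K$-equivariant spectral sequence
$$H^j(Z,\Omega_Z^i\otimes Q)\otimes_KC(-i)\Longrightarrow H^{i+j}_{\text{proét}}(Z_C,Q\otimes\widehat{\mathscr O}).$$
It degenerates, because $C(i)^{G_K}=0$ for $i\neq0$ [Tat67]. So $b_Z(Q)$ is the total dimension of the cohomology of $\widehat{\mathscr O}(\chi_Q)$ on $Z_C$.

The cover $[p^n]$ defines a local system $\mathbb L_n$ on $Z_C$, free of rank one over $\Lambda_n=(\mathbb Z/p^n)[T/p^nT]$. Put $R=R\varprojlim_nR\Gamma(Z_C,\mathbb L_n)$. The complex $R\otimes^L_\Lambda\mathbb F_p=R\Gamma(Z_C,\mathbb F_p)$ has finite total cohomology [Sch13a, Theorem 5.1]. Hence $R$ is a perfect complex of $\Lambda$-modules.

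The same theorem, with dévissage, shows that
$$R\Gamma(Z_C,\mathbb L_n)\otimes\mathscr O_C\to R\Gamma(Z_C,\mathbb L_n\otimes\mathscr O^+)$$
is an almost isomorphism. It is linear over $\Lambda_n\otimes\mathscr O_C$. For large $n$, the character $\chi_Q\bmod p^k$ factors through $\Lambda_n$, and we take the derived tensor product with $\mathscr O_C/p^k$ along it. This commutes with $R\Gamma$, since $Z_C$ is quasi-compact, separated and of finite cohomological dimension. Passing to the limit over $k$ and inverting $p$ gives
$$R\otimes^L_{\Lambda,\chi_Q}C\cong R\Gamma_{\text{proét}}(Z_C,\widehat{\mathscr O}(\chi_Q)).$$

All of this applies to $Q^a$ as well. Represent $R$ by a bounded complex of finite free modules. By Lemma 5.2, every minor of a differential which vanishes at $\chi_Q$ also vanishes at $\chi_Q^a$. So the ranks of the differentials at $\chi_Q^a$ are at most their ranks at $\chi_Q$, which gives the inequality. ∎

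**Corollary 5.4.** *For any $Q\in A^\vee(K)$, there is $N\geq1$ such that $h^j(Z,\Omega_Z^i\otimes Q^a)=h^j(Z,\Omega_Z^i\otimes Q)$ for all $i,j$ and all $a\equiv1\bmod N$.*

*Proof.* The group $A^\vee(K)$ is profinite, so $Q^n\in U$ for some $n\geq1$. Let $Z'\to A$ be the base change of $Z\to A$ along $[n]$. Then
$$b_{Z'}(Q^{na})=\sum_{\tau\in A^\vee[n](\overline K)}\ \sum_{i,j}h^j(Z,\Omega_Z^i\otimes Q^a\otimes\tau).$$
If $N$ is sufficiently divisible and $a\equiv1\bmod N$, then $Q^a$ is close to $Q$. By semicontinuity, each term on the right is then at most its value at $a=1$. By Proposition 5.3, their sum is at least its value at $a=1$. So every term is constant. ∎

### 5.3. Proof of Theorem D

Let $H$ be the Zariski closure of the group generated by a point $Q\in A^\vee(\overline K)$. For $b\in\mathbb Z$ and $N\geq1$, the closure of $\{Q^a:a\equiv b\bmod N\}$ is a union of connected components of $H$. Each of these is a torsion coset.

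Both sets in the theorem are Zariski closed. There are only countably many torsion cosets, and $\overline K$ is uncountable. It therefore suffices to show that each point of either set lies on a torsion coset contained in that set. For the first set, this follows from Corollary 5.4 after enlarging $K$.

For the second set, we argue as in [CH04]. Let $0\neq s\in H^0(X,\omega_X^m\otimes P)$, and write $P=Q^m$. Apply §3.2 to $M=\omega_X\otimes Q$. The root $t$ defines a nonzero section of $\mathscr G_s\otimes Q$.

By Corollary 5.4, $h^0(Z,\omega_Z\otimes Q^a)$ is constant for $a\equiv1\bmod N$. Applying semicontinuity to each eigensheaf of $\pi_*\omega_Z$, and replacing $N$ by a multiple, we find that $h^0(X,\mathscr G_s\otimes Q^a)$ is constant too, and hence nonzero. By (3.1),
$$H^0(X,\omega_X^m\otimes Q^{m-1+a})\neq0\qquad\text{for all }a\equiv1\bmod N.$$
The closure of these points contains a torsion coset through $P$. ∎

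## 6. Abelian varieties with good reduction

In this section, we prove the implication (2) ⇒ (1) of Theorem A.

For a coherent sheaf $\mathscr F$ on $A$, put $V^i(\mathscr F)=\{P\in A^\vee:H^i(\mathscr F\otimes P)\neq0\}$. One calls $\mathscr F$ a *GV-sheaf* if $\operatorname{codim}V^i(\mathscr F)\geq i$ for all $i$. We use three algebraic facts from [Hac04] (see also [PS14, HPS18]).

1. Fix an ample $L$ on $A^\vee$, and let $\varphi_l\colon A^\vee\to A$ be the isogeny defined by $L^l$. If $\varphi_l^*\mathscr F\otimes L^l$ has no higher cohomology for all large $l$, then $\mathscr F$ is a GV-sheaf.
2. A nonzero GV-sheaf has $V^0\neq\emptyset$.
3. A GV-sheaf with $V^0=\{\mathscr O_A\}$ is *unipotent*, that is, an iterated extension of copies of $\mathscr O_A$.

**Lemma 6.1.** *For any morphism $f\colon X\to A$ from a manifold and any $m\geq1$, the sheaf $\mathscr F_m$ is a GV-sheaf.*

*Proof.* Take $L$ very ample. The sheaf $\varphi_l^*\mathscr F_m$ is the direct image of the $m$-canonical bundle of the étale cover $X\times_AA^\vee$. The bound in Proposition 3.4 does not depend on the source, so fact (1) applies. ∎

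**Proposition 6.2.** *Suppose that $A$ has good reduction and $\kappa(X)=0$, and let $0\neq s\in H^0(X,\omega_X^m)$. For any morphism $f\colon X\to A$, the fibers of the sheaves $\mathscr F_{km}$ have dimension bounded independently of $k\geq1$.*

*Proof.* We first reduce to the case where $f^*\colon A^\vee\to\operatorname{Pic}(X)$ is injective. Let $X\to Y\to A$ be the Stein factorization, so that $Y$ is normal and projective. Let $A'$ be the dual of the image of $A^\vee$ in $\operatorname{Pic}^0(Y)$. Up to translation, $f$ factors as $X\to A'\to A$. The second map has finite kernel, $A'$ has good reduction, and $A'^\vee$ injects into $\operatorname{Pic}(X)$. We may thus replace $A$ by $A'$.

Next we show that $\mathscr F_{km}$ is unipotent. Let $P$ have finite order $n$, and let $u$ be a nonzero section of $\omega_X^{km}\otimes P$. Since $\kappa(X)=0$, the forms $u^n$ and $s^{kn}$ are proportional. So $\operatorname{div}u=k\operatorname{div}s$, and $P$ is trivial. Theorem D now gives $V^0(\mathscr F_{km})=\{\mathscr O_A\}$, and we conclude by Lemma 6.1 and fact (3).

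Let $\pi\colon Z\to X$, $t$ and $D$ be as in §3.2, with $M=\omega_X$. We regard $t$ as a top form on $Z$, which has no zeros outside $D$. For $k\geq0$, let $\mathscr H_k$ be the direct summand of
$$(f\pi)_*\,\omega_Z(D+k\pi^*\operatorname{div}s)$$
on which $\mu_m$ acts as it does on $t$.

A global section of $\mathscr H_k$ has the form $t\varphi$, where $\varphi$ is a meromorphic function on $X$ with poles only along $\operatorname{div}s$. Then $\varphi s^n$ is a pluricanonical form for large $n$, so $\varphi$ is constant. Hence
$$H^0(A,\mathscr H_k)=H^0(A,\mathscr H_0)=Kt.$$
For any sheaf $\mathscr E$ on $Z$, the Leray map $H^1(A,(f\pi)_*\mathscr E)\to H^1(Z,\mathscr E)$ is injective. So Proposition 3.1 shows that $H^1(A,\mathscr H_0)\to H^1(A,\mathscr H_k)$ is injective. It follows that
$$H^0(A,\mathscr H_k/\mathscr H_0)=0.$$

Consequently, every map from a unipotent bundle to $\mathscr H_k/\mathscr H_0$ is zero. The injection $\mathscr F_{km}\to\mathscr H_k$ given by $u\mapsto t\,u/s^k$ therefore has image in $\mathscr H_0$. So the vector bundle $\mathscr F_{km}$ has rank at most $\operatorname{rk}\mathscr H_0$. ∎

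*Proof of Theorem A, (2) ⇒ (1).* We may assume that $A$ has good reduction and that $\kappa(F)\geq0$. Then some $\mathscr F_m$ with $m\geq1$ is nonzero. By Lemma 6.1 and fact (2), $V^0(\mathscr F_m)$ is nonempty. By Theorem D, it contains a torsion point. Hence $\kappa(X)\geq0$.

Resolve a pluricanonical map whose image has dimension $\kappa(X)$, and take its Stein factorization. This gives a morphism $h\colon X\to B$ with connected fibers onto a normal projective variety of dimension $\kappa(X)$. Lemma 2.2 applies to $h$ and shows that its very general fiber $G=X_b$ has $\kappa(G)=0$.

Let $g=(h,f)\colon X\to B\times A$, and let $W$ be its image. For very general $b$, generic base change identifies the restriction of $g_*\omega_X^n$ to $\{b\}\times A$ with $(f|_G)_*\omega_G^n$, for all $n$. By Proposition 6.2 and semicontinuity, the generic ranks of the sheaves $g_*\omega_X^{km}$ on $W$ are bounded in $k$, for a suitable $m$. Thus $\kappa(g)=0$.

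Finally, $R_f\subset R_g$. Comparing transcendence degrees over $K$, we obtain
$$\dim A+\kappa(F)\leq\dim W+\kappa(g)\leq\dim A+\kappa(X).\qquad∎$$

## 7. Abelian varieties with bad reduction

In this section, we construct the counterexamples in Theorem A. As in the complex examples of [Uen75, §15], we suspend an automorphism of a non-algebraic torus. To produce it, we lift an abelian variety in characteristic $p$ together with an automorphism, a device which Petrov [Pet21] used to violate Hodge symmetry.

**Lemma 7.1.** *After a finite extension of $K$, there is a two-dimensional manifold $S$ with a nowhere vanishing $2$-form $\Omega$ and an automorphism $\varepsilon$ such that $\varepsilon^*\Omega=u\Omega$, where $|u|=1$ and $u$ is not a root of unity.*

*Proof.* Choose an imaginary quadratic field $k_1$ and a real quadratic field $k_2$ in which $p$ is inert. Identify both $\mathscr O_{k_i}\otimes\mathbb Z_p$ with the unramified quadratic extension $\mathbb Z_{p^2}$ of $\mathbb Z_p$, and write $w\mapsto\bar w$ for its nontrivial automorphism. Let $\varepsilon\in\mathscr O_{k_2}^\times$ have infinite order.

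Let $\mathcal E/\mathscr O_K$ be an elliptic curve with complex multiplication by $\mathscr O_{k_1}$. Its reduction is supersingular. The ring $\mathbb Z_{p^2}$ acts on $\mathcal G=\mathcal E[p^\infty]$, and it acts on the Lie algebra through an embedding $\iota\colon\mathbb Z_{p^2}\to\mathscr O_K$. The abelian surface $\mathcal B=\mathcal E\otimes_{\mathbb Z}\mathscr O_{k_2}$ has $p$-divisible group
$$\mathcal G\otimes_{\mathbb Z_p}\mathbb Z_{p^2}\cong\mathcal G\times\mathcal G,$$
on which $\varepsilon$ acts as $(\varepsilon,\bar\varepsilon)$.

Denote special fibers by a subscript $0$. After enlarging $K$, the ring $\operatorname{End}(\mathcal G_0)$ is the maximal order in the quaternion division algebra over $\mathbb Q_p$. It contains an isogeny $\Pi$ with $\Pi\bar w=w\Pi$ for all $w\in\mathbb Z_{p^2}$. The finite subgroup scheme $0\times\ker\Pi$ of $\mathcal B_0$ is stable under $\varepsilon$. Let $\mathcal S_0$ be the quotient. The map $(1,\Pi)$ identifies $\mathcal S_0[p^\infty]$ with $\mathcal G_0\times\mathcal G_0$, and $\varepsilon$ now acts as $(\varepsilon,\varepsilon)$.

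This action lifts to $\mathcal G\times\mathcal G$. By the Serre–Tate theorem [Kat81, Theorem 1.2.1], the pair $(\mathcal S_0,\varepsilon)$ lifts to a formal abelian scheme over $\mathscr O_K$ with this $p$-divisible group. Let $S$ be its generic fiber, and let $\Omega$ be a nonzero invariant $2$-form. Then $u=\iota(\varepsilon)^2$ has the stated properties. ∎

**Proposition 7.2** (= Theorem A, (1) ⇒ (2))**.** *If $A$ does not have potentially good reduction, there is a locally trivial fibration $f\colon X\to A$ with fiber $S$ and $\kappa(X)=-\infty$.*

*Proof.* After enlarging $K$, Raynaud's uniformization [BL91] gives $A=E/\Gamma$. Here $E$ is an extension of an abelian variety $B$ by a split torus, and $\Gamma\neq0$ is a lattice. Choose a surjection $\nu\colon\Gamma\to\mathbb Z$, and put
$$X=(S\times E)/\Gamma,\qquad\gamma\cdot(x,z)=(\varepsilon^{\nu(\gamma)}x,\ z+\gamma).$$
Since $E\to A$ is a topological covering, $X\to A$ is locally trivial with fiber $S$. In particular, $X$ is a manifold.

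Let $dz$ be a nonzero invariant top form on $E$. As $S$ is proper, an $m$-canonical form on $X$ pulls back to $\varphi(z)(\Omega\wedge dz)^m$, where $\varphi$ is analytic on $E$ and
$$\varphi(z+\gamma)=u^{-m\nu(\gamma)}\varphi(z).$$
Since $|u|=1$ and $A$ is quasi-compact, $\varphi$ is bounded. A bounded Laurent series on a torus is constant, so $\varphi$ descends to the proper variety $B$ and is constant. As $u^m\neq1$ for $m\geq1$, it vanishes. ∎

**Remark 7.3.** In this example $\omega_X=f^*P^{-1}$, where $P\in A^\vee$ is defined by a character of $\Gamma$. The proof shows that $P$ is not torsion, and $V^0(f_*\omega_X)=\{P\}$. Hence Theorem D also fails for every abelian variety without potentially good reduction.

## 8. Curves and varieties of maximal Albanese dimension

In this final section, we combine Theorems A and B.

*Proof of Corollary C.* For (1), there is nothing to prove in genus zero, and Theorem B treats genus at least two. Theorem A treats genus one, since an elliptic curve has potentially good reduction exactly when $|j|\leq1$.

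For (2), let $Y\to Y'\to\operatorname{Alb}(Y)$ be the Stein factorization, whose first map is birational. By [Kaw81, Theorem 13], $Y'$ has a finite étale cover $B\times W$. Here $B$ is isogenous to an abelian subvariety of $\operatorname{Alb}(Y)$, and $W$ is of general type and has dimension $\kappa(Y)$.

Pull $X$ back to this cover, resolve $W$, and modify the source. We obtain a fibration $X'\to B\times W$, with $W$ smooth, whose very general fiber has Kodaira dimension $\kappa(F)$. We have $\kappa(X')=\kappa(X)$, since the canonical ring of a finite étale cover of $X$ is integral over $R(X)$.

Apply Theorem B to $X'\to W$, and Theorem A to $X'_w\to B$ for very general $w$. This gives
$$\kappa(X)=\dim W+\kappa(X'_w)\geq\kappa(Y)+\kappa(F).\qquad∎$$

## References

[Amb14] F. Ambro, *An injectivity theorem*, Compos. Math. 150 (2014).

[BH22] B. Bhatt and D. Hansen, *The six functors for Zariski-constructible sheaves in rigid geometry*, Compos. Math. 158 (2022).

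[BL91] S. Bosch and W. Lütkebohmert, *Degenerating abelian varieties*, Topology 30 (1991).

[CH04] J. A. Chen and C. Hacon, *On the irregularity of the image of the Iitaka fibration*, Comm. Algebra 32 (2004).

[Con99] B. Conrad, *Irreducible components of rigid spaces*, Ann. Inst. Fourier 49 (1999).

[Con06] B. Conrad, *Relative ampleness in rigid geometry*, Ann. Inst. Fourier 56 (2006).

[CP17] J. Cao and M. Păun, *Kodaira dimension of algebraic fiber spaces over abelian varieties*, Invent. Math. 207 (2017).

[DW05] C. Deninger and A. Werner, *Line bundles and $p$-adic characters*, Progr. Math. 239 (2005).

[EK21] H. Esnault and M. Kerz, *Étale cohomology of rank one $\ell$-adic local systems in positive characteristic*, Selecta Math. 27 (2021).

[EV92] H. Esnault and E. Viehweg, *Lectures on vanishing theorems*, Birkhäuser, 1992.

[Fon82] J.-M. Fontaine, *Sur certains types de représentations $p$-adiques du groupe de Galois d'un corps local; construction d'un anneau de Barsotti–Tate*, Ann. of Math. 115 (1982).

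[GL91] M. Green and R. Lazarsfeld, *Higher obstructions to deforming cohomology groups of line bundles*, J. Amer. Math. Soc. 4 (1991).

[Hac04] C. Hacon, *A derived category approach to generic vanishing*, J. Reine Angew. Math. 575 (2004).

[HJL26] Z. Hu, Y. Ji and K. Liu, *Log abundance via pluricanonical nonvanishing*, arXiv:2612.25116.

[HPS18] C. Hacon, M. Popa and C. Schnell, *Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and Păun*, Contemp. Math. 712 (2018).

[Kat81] N. Katz, *Serre–Tate local moduli*, Lecture Notes in Math. 868 (1981).

[Kaw81] Y. Kawamata, *Characterization of abelian varieties*, Compos. Math. 43 (1981).

[Kaw82] Y. Kawamata, *Kodaira dimension of algebraic fiber spaces over curves*, Invent. Math. 66 (1982).

[Kaw85] Y. Kawamata, *Minimal models and the Kodaira dimension of algebraic fiber spaces*, J. Reine Angew. Math. 363 (1985).

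[Kie67] R. Kiehl, *Der Endlichkeitssatz für eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie*, Invent. Math. 2 (1967).

[Kol86] J. Kollár, *Higher direct images of dualizing sheaves I*, Ann. of Math. 123 (1986).

[Köp74] U. Köpf, *Über eigentliche Familien algebraischer Varietäten über affinoiden Räumen*, Schr. Math. Inst. Univ. Münster (1974).

[Lai11] C.-J. Lai, *Varieties fibered by good minimal models*, Math. Ann. 350 (2011).

[LLZ23] K.-W. Lan, R. Liu and X. Zhu, *De Rham comparison and Poincaré duality for rigid varieties*, Peking Math. J. 6 (2023).

[Lüt74] W. Lütkebohmert, *Der Satz von Remmert–Stein in der nichtarchimedischen Funktionentheorie*, Math. Z. 139 (1974).

[MR21] J. S. Morrow and G. Rosso, *A non-Archimedean analogue of Campana's notion of specialness*, arXiv preprint, 2021.

[OAI26] OpenAI, *Log abundance in characteristic zero*, preprint, 2026.

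[Pet21] A. Petrov, *Rigid-analytic varieties with projective reduction violating Hodge symmetry*, Compos. Math. 157 (2021).

[PS14] M. Popa and C. Schnell, *On direct images of pluricanonical bundles*, Algebra Number Theory 8 (2014).

[Sch13a] P. Scholze, *$p$-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).

[Sch13b] P. Scholze, *Perfectoid spaces: a survey*, Current Developments in Mathematics 2012 (2013).

[Sen73] S. Sen, *Lie algebras of Galois groups arising from Hodge–Tate modules*, Ann. of Math. 97 (1973).

[Sim93] C. Simpson, *Subspaces of moduli spaces of rank one local systems*, Ann. Sci. École Norm. Sup. 26 (1993).

[Tat67] J. Tate, *$p$-divisible groups*, Proc. Conf. Local Fields, Springer, 1967.

[Tem18] M. Temkin, *Functorial desingularization over $\mathbb Q$: boundaries and the embedded case*, Israel J. Math. 224 (2018).

[Uen75] K. Ueno, *Classification theory of algebraic varieties and compact complex spaces*, Lecture Notes in Math. 439 (1975).

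[Uen87] K. Ueno, *Compact rigid analytic spaces with special regard to surfaces*, Adv. Stud. Pure Math. 10 (1987).

[vdP92] M. van der Put, *Serre duality for rigid analytic spaces*, Indag. Math. 3 (1992).

[Vie83] E. Viehweg, *Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces*, Adv. Stud. Pure Math. 1 (1983).

[Wan21] J. Wang, *On the Iitaka conjecture $C_{n,m}$ for Kähler fibre spaces*, Ann. Fac. Sci. Toulouse Math. 30 (2021).
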